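\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\def\V{\mathcal V}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\HH{\mathbb H}
\def\s{\mathfrak s}
\def\t{\mathfrak t}
\def\eps{\varepsilon}
\def\BM{H^{\mathrm{BM}}}
\def\db{d_{\mathrm{bot}}}
\def\dt{d_{\mathrm{top}}}
\def\Short{\operatorname{Short}}

\begin{document}

\title{Correction terms for signed hyperplane arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define a filtered homology theory for signed integral hyperplane arrangements, using the sublevel sets of a piecewise linear function, and prove that it is invariant under hyperplane Reidemeister moves and Gale duality. The theory has numerical invariants, which we call correction terms. They distinguish all reduced alternating arrangements, and this proves the analogue of Tait's flyping conjecture for regular matroids. For a link, the correction terms are indexed by the spin$^c$ structures on the branched double cover, and we show that they satisfy the Ozsv\'ath--Szab\'o inequality for definite branched cobordisms. We obtain concordance invariants with an elementary definition. We also obtain proofs, with no gauge theory or holomorphic curves, of Donaldson's diagonalization theorem for branched double covers of $S^4$ and of the lattice obstruction to slicing an alternating knot.
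\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Lambda$ be a free abelian group of finite rank. A \emph{signed arrangement} $\V$ in $\Lambda$ is a finite list of vectors $\nu_e\in\Lambda^*$, $e\in E$, each with a sign $\eps_e=\pm1$. Its hyperplanes are the kernels of the $\nu_e$, and it has a quadratic form
$$Q(x)=\sum_{e\in E}\eps_e\,\nu_e(x)^2 .$$
Signed graphs give examples, and so do link projections, for which $Q$ is the Goeritz form. Reidemeister moves have been extended to signed graphs \cite{BR}, matroids \cite{SW} and arrangements \cite{DL}. Dancso and Licata \cite{DL} proposed to develop link homology in this generality, with odd Khovanov homology as their model. They close by comparing their theory with a result of Greene \cite{Gr}: the Heegaard Floer homology of the branched double cover determines the Tait graph of a reduced alternating diagram up to 2-isomorphism. That result rests on the correction terms of Ozsv\'ath and Szab\'o \cite{OS1}, which are also strong enough to prove Donaldson's diagonalization theorem \cite{Do}. They are defined by holomorphic curves, starting from a three-manifold, and a general arrangement has no three-manifold attached to it.

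In this paper we construct correction terms directly from the arrangement. Let $\Psi:\R\to\R$ be the piecewise linear function that interpolates $t^2$ between consecutive integers. For a characteristic covector $\chi$ of $Q$, set
\begin{equation}\label{eq:Phi}
\Phi_\chi(x)=\sum_{e\in E}\eps_e\,\Psi(\nu_e(x))-\chi(x)+\frac{\chi^2-\sigma(Q)}4,\qquad x\in\Lambda_\R .
\end{equation}
Our homology groups are the Borel--Moore homology groups of the sublevel sets of $\Phi_\chi$. When $Q$ is non-degenerate, the correction term $d(\V,\chi)$ is the minimax value of $\Phi_\chi$. The construction works because $\Psi$, like $t^2$, satisfies a star--triangle relation.

The first part of the paper, Section \ref{sec:arr}, is about arrangements. We prove that the homology is invariant under Reidemeister moves (Theorem \ref{thm:reid}) and Gale duality (Proposition \ref{prop:gale}). We then show that two reduced alternating arrangements which are related by these operations are isomorphic (Theorem \ref{thm:tait}). Flypes do not change the arrangement of a diagram, so this is the form taken by Tait's flyping conjecture for regular matroids. The known proofs for links \cite{MT,Gr} use the three-sphere, and do not apply to non-planar arrangements.

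The second part, Section \ref{sec:links}, is about links. If $L$ has non-zero determinant, we obtain a rational number $d(L,\s)$ for each spin$^c$ structure $\s$ on the branched double cover $\Sigma(L)$. Our main result, Theorem \ref{thm:cob}, concerns a smooth link cobordism from $L_0$ to $L_1$ whose branched double cover $W$ is negative definite with $b_1(W)=0$. It states that every spin$^c$ structure $\t$ on $W$ satisfies
$$d(L_1,\t|_{\Sigma(L_1)})\ \ge\ d(L_0,\t|_{\Sigma(L_0)})+\frac{c_1(\t)^2+b_2(W)}4 .$$
It follows that the $d(L,\s)$ obstruct concordance. We also recover Donaldson's theorem for double covers of $S^4$, and the lattice embedding obstruction on which Lisca's classification of slice two-bridge knots \cite{Li} is based. These last two statements are known, but as far as we know all earlier proofs use gauge theory or Heegaard Floer theory. Khovanov homology has replaced gauge theory in the proof of the Milnor conjecture \cite{Ra} and in the detection of some exotic four-manifolds \cite{RW}, but we know of no restriction on intersection lattices obtained from it.

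The closest earlier construction is N\'emethi's lattice cohomology \cite{Ne}. It is defined for a negative definite plumbing by giving weights $Q(x)-\chi(x)$, up to normalization, to the vertices of a cubical grid. We use the same weights, but replace the grid by the periodic arrangement $\{\nu_e\in\Z\}$ and allow $Q$ to be indefinite. Minimax values of functions that are quadratic at infinity are familiar from Viterbo's work on generating functions \cite{Vi}. For alternating links our formula reduces to that of Ozsv\'ath and Szab\'o \cite{OS2}. The use of Elkies' theorem \cite{El} to deduce diagonalization follows \cite{OS1}, and the lattice gluing in Section \ref{sec:alt} is Greene's. Concordance invariants of a different kind were obtained from odd Khovanov homology by Daemi \cite{Da}. From \cite{DL} we take the setting and the moves, but none of the chain complexes.

\subsection{Linear algebra of signed arrangements}\label{sec:linalg}

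Two arrangements are \emph{isomorphic} if they differ by an isomorphism of lattices, a reordering of the vectors, and replacing some $\nu_e$ by $-\nu_e$. An arrangement is \emph{regular} if every subset of its vectors generates a direct summand of $\Lambda^*$. Graphs give regular arrangements, and so do regular matroids. If the $\nu_e$ generate $\Lambda^*$, the \emph{Gale dual} $\V^\vee$ consists of the coordinate functions $y_e$, with signs $-\eps_e$, on the lattice
$$\Lambda^\vee=\Big\{y\in\Z^E:\ \sum_e y_e\nu_e=0\Big\}.$$
The Gale dual of a regular arrangement is regular.

Let $Q$ be any integral symmetric bilinear form on $\Lambda$, and write $Q(x)=Q(x,x)$. We denote its radical by $K\subset\Lambda$, the rank of $K$ by $n$, its signature by $\sigma$, and the dimension of a maximal negative definite subspace by $q$. By a \emph{characteristic covector} we mean an element $\chi\in\Lambda^*$ which vanishes on $K$ and satisfies $\chi(x)\equiv Q(x)\pmod 2$. Such a $\chi$ has a \emph{center} $c\in\Lambda_\R$, unique modulo $K_\R$, with $\chi=2Q(c,\cdot)$. We set $\chi^2=4Q(c)$.

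Let $S$ be the set of characteristic covectors modulo $2Q\Lambda$. It is a torsor over the torsion subgroup of $\Lambda^*/Q\Lambda$, with $\lambda$ acting by $\chi\mapsto\chi+2\lambda$. It carries the function
$$\rho(\chi)=\frac{\chi^2-\sigma}4\in\Q/2\Z .$$
If $\Lambda$ is an orthogonal sum $\Lambda'\perp H$ with $H$ unimodular, then restriction of covectors identifies $S$ with $S'$. This identification preserves $\rho$, by van der Blij's congruence for $H$.

Finally, let $p(t)=\{t\}(1-\{t\})$, where $\{t\}$ is the fractional part, so that $\Psi(t)=t^2+p(t)$. The function $\Psi$ is even and convex, with slope $2\lfloor t\rfloor+1$. Since it lies above the extension of each of its linear pieces,
\begin{equation}\label{eq:chord}
\Psi(t)\ \ge\ \kappa t-\frac{\kappa^2-1}4\qquad\text{for every odd integer }\kappa .
\end{equation}

\subsection{Reidemeister moves}

In the moves $R1^\vee$, $R2^\vee$ and $R3$ we have $\Lambda=\Lambda'\oplus\Z$, with last coordinate $z$. The forms $\alpha,\beta$, and all vectors that are not named, lie in $(\Lambda')^*$.
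\begin{itemize}
\item $R1$: Delete a zero vector.
\item $R1^\vee$: Delete the vector $z$ and pass to $\Lambda'$.
\item $R2$: Delete two equal vectors of opposite signs.
\item $R2^\vee$: Delete vectors $z$ and $z-\alpha$ of opposite signs, where $\alpha$ is primitive, and restrict the others to $\ker\alpha\subset\Lambda'$.
\item $R3$: Replace vectors $z-\alpha,\ z-\beta,\ z$ of signs $\eps,\eps,-\eps$ by vectors $\alpha-\beta,\ \alpha,\ \beta$ of signs $\eps,-\eps,-\eps$, and pass to $\Lambda'$. Both values of $\eps$ are allowed.
\end{itemize}
These are the integral forms of the moves in \cite{DL}, except that we allow unframed first moves and require the two vectors in $R2^\vee$ to be independent. For graphs, they remove a loop, a leaf, a parallel pair and a series pair, and replace a star by a triangle.

\subsection{Borel--Moore homology}

Fix a field $\Bbbk$. For a locally compact space $X$, the group $\BM_i(X)$ is the dual of $H^i_c(X;\Bbbk)$. For a polyhedron it is the homology of locally finite chains. It is covariant for proper maps, and contravariant for covering maps. We use two standard consequences of the Leray spectral sequence with compact supports \cite{Bre}.
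\begin{itemize}
\item[(F1)] A proper surjection whose fibers are compact convex sets induces an isomorphism.
\item[(F2)] Let $A\subset X$ be closed. Suppose that $X\setminus A$ maps to a locally compact space, and that each fiber is empty or a finite disjoint union of closed half-spaces. Then $\BM_*(A)\to\BM_*(X)$ is an isomorphism.
\end{itemize}
The second holds because a closed half-space has no compactly supported cohomology.

\section{Homology for signed arrangements}\label{sec:arr}

It is convenient to work in slightly greater generality. A \emph{weighted lattice} is a triple $(\Lambda,Q,P)$, where $Q$ is an integral form and $P:\Lambda_\R\to\R$ is continuous and $\Lambda$-periodic. A signed arrangement determines one, with $P(x)=\sum_e\eps_e\,p(\nu_e(x))$.

\subsection{Sublevel sets and correction terms}

For a characteristic covector $\chi$ with center $c$, put
$$\Phi_\chi(x)=Q(x-c)+P(x)-\frac\sigma4 .$$
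For an arrangement this is the function (\ref{eq:Phi}). It is invariant under translation by $K$. Changing $\chi$ by an element of $2Q\Lambda$ translates it by an element of $\Lambda$.

\begin{definition}
For $\s=[\chi]\in S$ and $\ell\in\R$, let $X_\ell=\{\Phi_\chi\le\ell\}/K$, and set
$$\HH_j(\s,\ell)=\BM_{j+q}(X_\ell).$$
The closed inclusions $X_\ell\subset X_{\ell'}$, for $\ell\le\ell'$, give maps between these groups. We denote the direct limit by $\HH_j(\s,\infty)$. Two weighted lattices are \emph{equivalent} if there is an isomorphism of their torsors $S$ which preserves $\rho$ and is covered by isomorphisms of these directed systems.
\end{definition}

\begin{lemma}\label{lem:limit}
Let $T$ be the torus $K_\R/K$. Then $\HH_j(\s,\infty)\cong H_j(T)$. If $N$ is any maximal negative definite subspace and $a\in\Lambda_\R$ is any point, then the image of $a+N$ generates $\HH_0(\s,\infty)$, and $(a+N+K_\R)/K$ generates $\HH_n(\s,\infty)$. The map $\HH_*(\s,\ell)\to\HH_*(\s,\infty)$ is zero for $\ell\ll0$ and onto for $\ell\gg0$.
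\end{lemma}

\begin{proof}
Let $B_\ell=\{Q(x-c)\le\ell\}/K$. Since $P$ is bounded, there is a constant $C$ with $B_{\ell-C}\subset X_\ell\subset B_{\ell+C}$ for all $\ell$. Choose an orthogonal decomposition $\Lambda_\R=\Pi\oplus N\oplus K_\R$ with $\Pi$ positive definite, and take $c$ as origin. Projection along $\Pi$ is a proper map $B_\ell\to N\times T$ whose non-empty fibers are balls.

For $\ell\ge0$ this map is onto, so (F1) gives $\BM_{j+q}(B_\ell)\cong H_j(T)$, compatibly with inclusions. For $\ell<0$ its image is empty or the product of a compact space with a closed half-line, so $\BM_*(B_\ell)=0$. This proves everything for $a=c$. Translating from $c$ to $a$ is a proper homotopy which stays in $B_\ell$ for large $\ell$.
\end{proof}

\begin{definition}
The \emph{correction term} $\db(\s)$ is the infimum of the $\ell$ for which $\HH_0(\s,\ell)\to\HH_0(\s,\infty)$ is non-zero. We define $\dt(\s)$ in the same way using $\HH_n$. When $Q$ is non-degenerate the two coincide, and we write $d(\s)$ or $d(\V,\s)$.
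\end{definition}

Equivalent weighted lattices have the same correction terms. For regular arrangements the definitions have a cellular form.

\begin{proposition}\label{prop:cells}
Let $\V$ be regular, with $Q$ non-degenerate. The hyperplanes $\{\nu_e=m\}$, $m\in\Z$, cut $\Lambda_\R$ into polytopes whose vertices are the points of $\Lambda$. The groups $\HH_*(\s,\ell)$ are computed by the locally finite chains on those cells all of whose vertices $x$ satisfy
$$Q(x)-\chi(x)+\frac{\chi^2-\sigma}4\le\ell .$$
In particular $d(\s)$ is rational, and $d(\s)\equiv\rho(\s)\pmod2$.
\end{proposition}

\begin{proof}
The $\nu_e$ span, so the cells are compact. At a vertex a spanning set of the $\nu_e$ takes integer values. By regularity this set generates $\Lambda^*$, so the vertex lies in $\Lambda$. The function $\Phi_\chi$ is affine on each cell.

A cell that is not contained in $X_\ell$ has an interior point at which $\Phi_\chi>\ell$. Radial projection from this point pushes the part of $X_\ell$ in the cell into the part of $X_\ell$ in its boundary. Doing this in decreasing order of dimension gives a proper deformation retraction of $X_\ell$ onto the stated subcomplex. The last claim holds because $Q(x)-\chi(x)$ is even.
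\end{proof}

\subsection{Reidemeister invariance}

We give two ways to eliminate variables. The first removes a definite direction, and the second removes a hyperbolic summand.

\begin{lemma}\label{lem:def}
Let $(\Lambda,Q,P)$ and $(\Lambda',Q',P')$ be weighted lattices such that $\Lambda=\Lambda'\oplus\Z$ and $Q(y,w)=Q'(y)+\eps w^2$, with $\eps=\pm1$. Set
$$u(y,w)=w^2-w+\eps\big(P(y,w)-P'(y)\big).$$
Suppose that for each $y$ the function $u(y,\cdot)$ is non-increasing up to some point, takes the value $0$ there, and is non-decreasing afterwards. Then the two weighted lattices are equivalent.
\end{lemma}

\begin{proof}
We have $K=K'$ and $S=S'$, and each class has a representative with center $(c',\frac12)$. For this representative $\Phi=\Phi'+\eps u$. Note that $u-(w^2-w)$ is bounded.

Suppose that $\eps=1$, so that $q=q'$. The fiber of $X_\ell$ over $y$ is a non-empty compact interval if $\Phi'(y)\le\ell$, and is empty otherwise. The projection $X_\ell\to X'_\ell$ is proper, and (F1) applies.

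Suppose that $\eps=-1$, so that $q=q'+1$. The fiber over $y$ is the whole line if $\Phi'(y)\le\ell$, and is a pair of disjoint closed half-lines otherwise. By (F2), the inclusion $X'_\ell\times\R\subset X_\ell$ is an isomorphism on homology. In both cases the isomorphisms commute with increasing $\ell$.
\end{proof}

\begin{lemma}\label{lem:hyp}
Let $(\Lambda,Q,P)$ be a weighted lattice. Let $I\subset\Lambda$ be a sublattice such that $Q$ vanishes on $I$ and the map $\Lambda\to I^*$ given by $Q$ is onto. Let $\Lambda'=I^\perp/I$, with the induced form $Q'$. Suppose that
\begin{enumerate}
\item the restriction of $P$ to $I^\perp_\R$ descends to a function $P'$ on $\Lambda'_\R$;
\item if $\chi$ vanishes on $I$ and $x\notin I^\perp_\R$, then every sublevel set of $\Phi_\chi$ on $x+I_\R$ is a closed half-space.
\end{enumerate}
Then $(\Lambda,Q,P)$ and $(\Lambda',Q',P')$ are equivalent.
\end{lemma}

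\begin{proof}
Choose a sublattice of $\Lambda$ that maps isomorphically to $I^*$. Together with $I$ it spans a unimodular lattice $H$ of signature zero, and $H^\perp\cong\Lambda'$. Hence $K=K'$, $S=S'$, $\sigma=\sigma'$ and $q=q'+\operatorname{rk}I$.

A characteristic covector is even on $I$, so each class has a representative $\chi$ that vanishes on $I$. Its center lies in $I^\perp_\R$. By (1), the restriction of $\Phi_\chi$ to $I^\perp_\R$ is therefore the pullback of $\Phi'_{\chi'}$. Thus the part of $X_\ell$ in $I^\perp_\R/K$ is $X'_\ell\times I_\R$. By (2), the rest of $X_\ell$ maps to $\Lambda_\R/(I_\R+K)$ with half-spaces as its non-empty fibers. Now apply (F2).
\end{proof}

\begin{theorem}\label{thm:reid}
Signed arrangements that differ by a Reidemeister move give equivalent weighted lattices.
\end{theorem}

\begin{proof}
The moves $R1$ and $R2$ change neither $Q$ nor $P$. For $R1^\vee$, apply Lemma \ref{lem:def} with $w=z$. Here $u=\Psi(z)-z$, which is convex with minimum $0$.

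For $R2^\vee$, apply Lemma \ref{lem:hyp} with $I$ the summand $\Z$. Pairing with its generator is $\pm\alpha$, which is primitive, and $I^\perp=\{\alpha=0\}$. On $I^\perp_\R$ the terms $p(z)$ and $p(z-\alpha)$ of $P$ cancel, which gives (1). If $\chi$ vanishes on $I$, then the only terms of (\ref{eq:Phi}) that depend on $z$ are $\pm(\Psi(z)-\Psi(z-\alpha))$. This is a monotone function of $z$, since $\Psi$ is convex. It differs from $\pm2\alpha z$ by a bounded amount, so it maps onto $\R$ when $\alpha\ne0$. This gives (2).

For $R3$, put $w=z-\alpha-\beta$. The identity
$$(z-\alpha)^2+(z-\beta)^2-z^2-(\alpha-\beta)^2+\alpha^2+\beta^2=w^2$$
shows that $Q=Q'+\eps w^2$. The function in Lemma \ref{lem:def} is
\begin{align*}
u&=w^2-w+p(z-\alpha)+p(z-\beta)-p(z)-p(\alpha-\beta)+p(\alpha)+p(\beta)\\
&=\Psi(z-\alpha)+\Psi(z-\beta)-\Psi(z)-\Psi(\alpha-\beta)+\Psi(\alpha)+\Psi(\beta)-(z-\alpha-\beta).
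\end{align*}
Regard $\alpha$ and $\beta$ as fixed real numbers. The first line is symmetric in them, and is unchanged if the same integer is added to $\alpha$ and $z$. So we may assume that $0\le\alpha\le\beta<1$. By the second line, the slope of $u$ in $z$ is
$$2\big(\lfloor z-\alpha\rfloor+\lfloor z-\beta\rfloor-\lfloor z\rfloor\big).$$
The quantity in parentheses lies between $\lfloor z\rfloor-2$ and $\lfloor z\rfloor$. It is therefore non-positive for $z<1$ and non-negative for $z>2$. On the intervals $(1,1+\alpha)$, $(1+\alpha,1+\beta)$ and $(1+\beta,2)$ it equals $-1$, $0$ and $1$. Hence $u$ is non-increasing up to $z=1+\alpha$ and non-decreasing afterwards. Its value there is
$$1+(1+\alpha-\beta)-(1+3\alpha)-(\beta-\alpha)+\alpha+\beta-(1-\beta)=0,$$
and Lemma \ref{lem:def} applies.
\end{proof}

\subsection{Properties}

\subsubsection{Gale duality}

\begin{proposition}\label{prop:gale}
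If the vectors of $\V$ generate $\Lambda^*$, then $\V$ and $\V^\vee$ give equivalent weighted lattices.
\end{proposition}

\begin{proof}
On $\widetilde\Lambda=\Lambda\oplus\Z^E$ consider
\begin{equation}\label{eq:Qtilde}
\widetilde Q(x,y)=\sum_e\big(2y_e\nu_e(x)-\eps_ey_e^2\big)=Q(x)-\sum_e\eps_e\big(y_e-\eps_e\nu_e(x)\big)^2
\end{equation}
and $\widetilde P=-\sum_e\eps_e\,p(y_e)$. Take $I=\Lambda\oplus0$ in Lemma \ref{lem:hyp}. Then $I^\perp/I=\Lambda^\vee$. Since $\widetilde P$ does not depend on $x$, the function $\widetilde\Phi$ is affine along $I_\R$, and it is non-constant there at points outside $I^\perp_\R$. So $\widetilde\Lambda$ is equivalent to $\V^\vee$.

To compare with $\V$, we eliminate the variables $y_e$ one at a time by Lemma \ref{lem:def}. At each step the term $-\eps_ep(y_e)$ of the periodic function is replaced by $\eps_ep(\nu_e(x))$. With $s=\eps_e\nu_e(x)$ and $w=y_e-s$, we have
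$$u=w^2-w+p(y_e)+p(s).$$
We may assume that $0\le s<1$, and then $u=\Psi(y_e)-(2s+1)y_e+2s$. This is convex in $y_e$. Its slope is $-2s$ on $(0,1)$ and $2-2s$ on $(1,2)$, and it vanishes at $y_e=1$.
\end{proof}

\subsubsection{An inequality from deletion}

The following is the algebraic content of Theorem \ref{thm:cob}. Subscripts refer to the two arrangements.

\begin{proposition}\label{prop:del}
Let $\V_0$ be obtained from $\V_1$ by deleting a set $A$ of positive vectors. Suppose that no non-zero element of $K_0$ is annihilated by all $\nu_e$, $e\in A$, and that $q_0=q_1+n_1$. Let $\chi_0,\chi_1$ be characteristic covectors with $\chi_1=\chi_0+\sum_{e\in A}\kappa_e\nu_e$, where the $\kappa_e$ are odd. Then
$$\dt(\V_1,\chi_1)\ \ge\ \db(\V_0,\chi_0)+\Delta,\qquad 4\Delta=(\chi_1^2-\sigma_1)-(\chi_0^2-\sigma_0)-\sum_{e\in A}(\kappa_e^2-1).$$
\end{proposition}

\begin{proof}
By (\ref{eq:Phi}) and (\ref{eq:chord}), we have $\Phi_1\ge\Phi_0+\Delta$ on $\Lambda_\R$. Let $Y_\ell=\{\Phi_1\le\ell\}\subset\Lambda_\R$. There are maps
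$$X^1_\ell=Y_\ell/K_1\ \longleftarrow\ Y_\ell\ \longrightarrow\ \{\Phi_0\le\ell-\Delta\}/K_0=X^0_{\ell-\Delta}.$$
The first is a covering. The form $Q_1=Q_0+\sum_A\nu_e^2$ is positive definite on $K_0$, so $Y_\ell$ meets the sum of $(K_0)_\R$ and any compact set in a compact set. Hence the second map is proper. Pulling back and pushing forward in degree $q_0=q_1+n_1$ gives maps
$$\theta_\ell:\HH_{n_1}(\V_1,\chi_1,\ell)\longrightarrow\HH_0(\V_0,\chi_0,\ell-\Delta),$$
which commute with increasing $\ell$.

Let $N_1$ be a maximal negative definite subspace for $Q_1$, and let $N=N_1\oplus(K_1)_\R$. On $N$ we have $Q_0\le Q_1\le0$. If $x\in N$ and $Q_0(x)=0$, then $x\in(K_1)_\R$ and $\nu_e(x)=0$ for all $e\in A$. Then $x\in(K_0)_\R$, and so $x=0$. Thus $Q_0$ is negative definite on $N$. Since $\dim N=q_0$, it is a maximal such subspace.

By Lemma \ref{lem:limit}, the class of $N/K_1$ generates $\HH_{n_1}(\V_1,\chi_1,\infty)$. Its image under $\theta_\infty$ is the class of $N$, which generates $\HH_0(\V_0,\chi_0,\infty)$. So if the first generator appears at level $\ell$, the second appears at level $\ell-\Delta$.
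\end{proof}

\subsubsection{Products and mirror images}

The product $\V\times\V'$ is the union of the two lists of vectors, on $\Lambda\oplus\Lambda'$. The mirror image $\overline\V$ is obtained by reversing all signs.

\begin{proposition}\label{prop:prod}
Let $\V$ and $\V'$ have non-degenerate forms.
\begin{enumerate}
\item The product of $\V$ with the empty arrangement in $\Z^m$ has $\db=\dt=d(\V,\cdot)$.
\item $d(\V\times\V',\chi+\chi')\le d(\V,\chi)+d(\V',\chi')$.
\item Let $\Pi$ be a maximal positive definite subspace. Then $d(\V,\chi)$ is the supremum of the $\ell$ for which $c+\Pi$ can be changed, by the boundary of a compact chain, to a cycle in $\{\Phi_\chi>\ell\}$.
\item $d(\V,\chi)+d(\overline\V,-\chi)\le0$.
\end{enumerate}
\end{proposition}

\begin{proof}
In (1) each $X_\ell$ is multiplied by an $m$-torus, and we use the K\"unneth formula. For (2), the set $X_\ell\times X'_{\ell'}$ is closed in the sublevel set of the product at $\ell+\ell'$, and the product of the two generators at infinity is a generator.

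For (3), let $r=\operatorname{rk}\Lambda$. Alexander duality gives $H^q_c(X)\cong H_{r-q}(\Lambda_\R,\Lambda_\R\setminus X)$, naturally in the closed set $X$. For large $\ell'$, the generator of $H_c^q(B_{\ell'})$ corresponds to a large disk in $c+\Pi$. The map $\HH_0(\s,\ell)\to\HH_0(\s,\infty)$ vanishes exactly when this generator restricts to zero on $X_\ell$. This happens exactly when the disk is trivial in $H_{r-q}(\Lambda_\R,\{\Phi_\chi>\ell\})$, which is the stated condition.

For (4), the function attached to $(\overline\V,-\chi)$ is $-\Phi_\chi$. A cycle as in (3) represents its generator at infinity, and lies in its sublevel set at $-\ell$.
\end{proof}

\subsection{Alternating arrangements}\label{sec:alt}

Call $\V$ \emph{alternating} if it is regular, its vectors span, and all its signs are positive. Then the $\nu_e$ embed $\Lambda$ isometrically in $\Z^E$ as a primitive sublattice, with orthogonal complement $\Lambda^\vee$. Call $\V$ \emph{reduced} if none of the vectors of $\V$ or $\V^\vee$ is zero. Equivalently, neither $\Lambda$ nor $\Lambda^\vee$ contains a unit vector.

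For a positive definite lattice of rank $r$, let $\Short(\Lambda)$ be the set of characteristic covectors that minimize $\chi^2$ in their class. Following \cite{Gr}, let $d_\Lambda(\s)=\min_{\chi\in\s}(\chi^2-r)/4$.

\begin{proposition}\label{prop:alt}
If $\V$ is alternating, then $d(\V,\s)=d_\Lambda(\s)$. Moreover $\Short(\Lambda)$ is the set of sums $\sum_e\pm\nu_e$.
\end{proposition}

\begin{proof}
Here $q=0$ and $\Phi_\chi$ is convex, so each $X_\ell$ is empty or compact and convex. Thus $d$ is the minimum of $\Phi_\chi$. This is attained at a vertex, and so at a point of $\Lambda$, where $\Phi_\chi(x)=((\chi-2Qx)^2-r)/4$. This proves the first claim.

It also shows that $\chi$ is short exactly when $0$ is a minimum of $\Phi_\chi$. Since $\Psi(t)=|t|$ near $0$, this says that $\chi(x)\le\sum_e|\nu_e(x)|$ for all $x$. Equivalently, $\frac12(\chi+\sum_e\nu_e)=\sum_eb_e\nu_e$ for some $b\in[0,1]^E$. The left side lies in $\Lambda^*$. Choose $b$ to be a vertex of the polytope of solutions. The $\nu_e$ with $0<b_e<1$ are then independent, and the corresponding part of the sum lies in $\Lambda^*$. By regularity these $b_e$ would be integers, so there are none.
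\end{proof}

We use the following gluing result of Greene \cite[\S2.4]{Gr}, a consequence of Elkies' theorem. If $\Lambda_1,\Lambda_2\subset\Z^m$ are primitive orthogonal complements and the restriction $\{\pm1\}^m\to\Short(\Lambda_1)$ is onto, then there is an isomorphism of torsors taking $d_{\Lambda_1}$ to $-d_{\Lambda_2}$. Conversely, two positive definite lattices that admit such an isomorphism embed as primitive orthogonal complements in some $\Z^m$, in such a way that $\{\pm1\}^m$ restricts onto both $\Short(\Lambda_1)$ and $\Short(\Lambda_2)$.

\begin{theorem}\label{thm:tait}
Two reduced alternating arrangements that are related by a sequence of Reidemeister moves, Gale dualities and isomorphisms are isomorphic.
\end{theorem}

\begin{proof}
Call them $\V$ and $\V'$. By Theorem \ref{thm:reid} and Propositions \ref{prop:gale} and \ref{prop:alt}, there is an isomorphism of torsors taking $d_{\Lambda'}$ to $d_\Lambda$. By Proposition \ref{prop:alt} and the gluing result, there is one taking $d_\Lambda$ to $-d_{\Lambda^\vee}$. Hence $\Lambda'$ and $\Lambda^\vee$ are primitive orthogonal complements in some $\Z^m$, and $\{\pm1\}^m$ restricts onto the short covectors of each.

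Let $\mu_1,\dots,\mu_m$ be the coordinate functions restricted to $\Lambda'$. The sets $\{\sum\pm\mu_i\}$ and $\{\sum\pm\nu'_e\}$ both equal $\Short(\Lambda')$. Maximizing over them gives
$$\sum_i|\mu_i(x)|=\sum_e|\nu'_e(x)|\qquad\text{for all }x\in\Lambda'_\R.$$
Compare the jumps in the derivatives of the two sides. Each non-zero $\mu_i$ is a multiple $a_i\nu'_e$ of a vector of $\V'$, and $a_i$ is an integer because $\nu'_e$ is primitive. Furthermore, the sum of the $|a_i|$ in a given direction is the number of vectors of $\V'$ in that direction. Since also $\sum\mu_i^2=\sum(\nu'_e)^2$, we get $\sum_i(a_i^2-|a_i|)(\mu_i/a_i)^2=0$, and every $a_i$ is $\pm1$.

No $\mu_i$ is zero, since otherwise $\Lambda^\vee$ would contain a unit vector. So the embedding $\Lambda'\subset\Z^m$ is the embedding $\Lambda'\subset\Z^{E'}$, up to a signed permutation of coordinates. The same argument applies to $\Lambda^\vee$, because $\V^\vee$ is regular and $\Lambda'$ has no unit vector. It shows that $\Lambda^\vee\subset\Z^m$ is the embedding $\Lambda^\vee\subset\Z^E$. Taking orthogonal complements identifies $\V'$ with $\V$.
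\end{proof}

In particular, two connected positive graphs without loops or bridges are 2-isomorphic whenever they are related by Reidemeister moves of signed graphs, whether or not any of the graphs involved is planar.

\section{Link projections and branched double covers}\label{sec:links}

In this section we first attach correction terms to a link, and index them by spin$^c$ structures. We then prove the cobordism inequality and give its applications.

\subsection{Signed arrangements from link projections}

Let $D$ be a diagram of a link $L$, shaded so that the unbounded region is unshaded. Let $\Lambda_D$ be the group of integer functions $x$ on the set of shaded regions, modulo constants. A crossing $e$ between shaded regions $u$ and $v$ gives the vector $\nu_e=x_u-x_v$. Its sign $\eps_e$ is the Goeritz sign of the crossing, with the convention fixed below. Let $b$ be the number of components of the Tait graph of the unshaded regions; it is $1$ if $D$ is connected. We let $\V(D)$ be the arrangement of the vectors $\nu_e$ in $\Lambda_D\oplus\Z^{b-1}$. It is regular.

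A Reidemeister move on $D$ changes $\V(D)$ by one of the moves of Section 1.2. The only move that changes $b$ is the removal of a shaded bigon which has the same shaded region at both ends. This is a move $R2$ on the arrangement. It leaves the coordinate of the bigon free, and this accounts for the new summand of $\Z^{b-1}$. By Theorem \ref{thm:reid}, the equivalence class of the weighted lattice is an invariant of $L$. For a connected diagram the other shading gives the Gale dual, so either shading may be used.

We recall a standard surgery description of $\Sigma(L)$; see \cite{AK} and \cite[\S3]{OS2}. Suppose that $D$ is connected, with $r+1$ shaded regions. Then $L$ is obtained from the unlink bounding these regions by attaching a half-twisted band at each crossing. The double cover of the unlink is $0$-surgery on an $r$-component unlink, and the double cover of each band move is the attachment of a 2-handle along the lift $C_e$ of the core of the band. The knots $C_e$ form an unlink, and $C_e$ links the $0$-framed components according to $\nu_e$. Our sign convention is that $C_e$ has framing $-\eps_e$.

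Thus $\Sigma(L)$ bounds a four-manifold $Z(D)$, built from a ball and 2-handles, whose intersection form is the form $\widetilde Q$ of (\ref{eq:Qtilde}). This form is the orthogonal sum of $Q$ and a unimodular lattice. So $H_1(\Sigma(L))=\Lambda^*/Q\Lambda$, and restriction to the boundary identifies $S(\V(D))$ with the set $S(\Sigma(L))$ of torsion spin$^c$ structures. Under this identification $\rho$ becomes the topological invariant $(c_1(\t)^2-\sigma(X))/4$ modulo $2$, which may be computed on any spin$^c$ four-manifold $(X,\t)$ with the given boundary.

We need to know that this identification does not depend on $D$. Take a base point above the diagram, and choose a lift of it to $\Sigma(L)$. The loop that goes down through a shaded region $u$ and comes back up through a shaded region $v$ lifts to a loop. Sending $x_u-x_v$ to its class defines a homomorphism $h_D:\Lambda_D^*\to H_1(\Sigma(L))$. The other lift of the base point gives $-h_D$.

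\begin{proposition}\label{prop:spinc}
For every diagram $D$ there is a unique bijection $\iota_D:S(\V(D))\to S(\Sigma(L))$ which preserves $\rho$ and satisfies $\iota_D(\chi+2\lambda)=\iota_D(\chi)+h_D(\lambda)$. These bijections commute with Reidemeister moves. For connected $D$, the bijection is the one given by $Z(D)$, up to conjugation.
\end{proposition}

\begin{proof}
The second difference of $\rho$ is twice the linking form, which is non-degenerate. So no non-trivial translation of $S$ preserves $\rho$, and this gives uniqueness.

If $D$ is connected, then the lift of the loop through the two shaded regions at $e$ is the $0$-framed push-off of $C_e$, whose class is $\nu_e$. The $\nu_e$ generate $\Lambda_D^*$. Hence the identification given by $Z(D)$ has the required properties, for one choice of lift.

Now consider a Reidemeister move in a disk. At most one shaded region lies inside the disk. Any $\lambda$ vanishing on $K$ is congruent modulo $Q\Lambda$ to a covector that does not involve this region. Indeed, for $R1^\vee$, $R2^\vee$ and $R3$ pairing with the characteristic function of the region maps $\Lambda$ onto $\Z$, and for $R2$ this function lies in $K$. On such covectors, the identification in Theorem \ref{thm:reid} is the one given by matching regions outside the disk. The corresponding loops can be chosen to be fixed by the isotopy. The identification also preserves $\rho$. So it carries a bijection with the two stated properties for one diagram to such a bijection for the other. This proves compatibility, and also existence for all diagrams.
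\end{proof}

Since $\Phi_{-\chi}(x)=\Phi_\chi(-x)$, correction terms are invariant under conjugation, and the choice of lift does not matter. We therefore have link invariants $\db(L,\s)$ and $\dt(L,\s)$ for $\s\in S(\Sigma(L))$. If $\det L\ne0$, they have a common value $d(L,\s)\in\Q$. The unknot has $\Lambda=0$ and $d=0$.

\subsection{Definite cobordisms}

\begin{theorem}\label{thm:cob}
Let $L_0$ and $L_1$ be links with non-zero determinant. Let $F\subset S^3\times[0,1]$ be a smooth cobordism from $L_0$ to $L_1$, not necessarily orientable, and let $W$ be the double cover branched along $F$. Suppose that $b_1(W)=0$ and that $W$ is negative definite. Then for every spin$^c$ structure $\t$ on $W$,
$$d(L_1,\t|_{\Sigma(L_1)})\ \ge\ d(L_0,\t|_{\Sigma(L_0)})+\frac{c_1(\t)^2+b_2(W)}4 .$$
\end{theorem}

\begin{proof}
Isotope $F$ so that it consists of $n_0$ minima, then a set $A$ of disjoint bands, and then $n_1$ maxima. Let $L_i'$ be the split union of $L_i$ with an $n_i$-component unlink, so that the bands lead from $L_0'$ to $L_1'$. Correspondingly $W$ consists of $n_0$ one-handles, a cobordism $W'$ with $|A|$ two-handles, and $n_1$ three-handles. Since $b_1(W)=0$ and the ends are rational homology spheres, the Euler characteristic gives
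\begin{equation}\label{eq:b2}
b_2(W)=|A|-n_0-n_1 .
\end{equation}

The non-separating spheres in $\Sigma(L_i')=\Sigma(L_i)\mathbin{\#}n_i(S^1\times S^2)$ bound balls in $W$. So the restriction $\s_i$ of $\t$ to $\Sigma(L_i')$ is the torsion structure corresponding to $\t|_{\Sigma(L_i)}$. Adding a split unknot to a diagram multiplies the arrangement by the empty arrangement in $\Z$. By Propositions \ref{prop:prod}(1) and \ref{prop:spinc},
\begin{equation}\label{eq:split}
\db(L_i',\s_i)=\dt(L_i',\s_i)=d(L_i,\t|_{\Sigma(L_i)}).
\end{equation}

We next arrange that each band move adds a positive vector. Shrinking the bands along their cores, we find a connected diagram of $L_0'$ in which each band is short and flat and lies in a region. We modify this diagram in a small ball about each band.
\begin{itemize}
\item Suppose that the band crosses an unshaded region, joining shaded regions $u$ and $v$. Put a kink in the boundary of $u$, creating a shaded region joined to $u$ by a crossing of sign $-1$. Up to isotopy, the band move now adds a crossing of sign $+1$ between the new region and $v$.
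\item Suppose that the band crosses a shaded region. Push its two ends across each other, creating a shaded bigon. Up to isotopy, the band move now adds a crossing of sign $+1$ parallel to the crossing of sign $-1$ in this bigon.
\end{itemize}
We obtain connected diagrams $D_0$ and $D_1$ of $L_0'$ and $L_1'$ with the same shaded regions. The arrangement $\V_0=\V(D_0)$ is obtained from $\V_1=\V(D_1)$ by deleting positive vectors $\nu_e$, $e\in A$, and
$$Z(D_1)=Z(D_0)\cup W'.$$

We check the hypotheses of Proposition \ref{prop:del}. The form $Q_i$ has nullity $b_1(\Sigma(L_i'))=n_i$. Since $b_1(W)=0$, the classes $\nu_e$, $e\in A$, of the attaching circles span $H_1(\Sigma(L_0');\Q)$, which is dual to $K_0\otimes\Q$. This is the first hypothesis. By (\ref{eq:Qtilde}) and additivity of the signature,
$$-b_2(W)=\sigma(W')=\sigma_1-\sigma_0-|A|.$$
With (\ref{eq:b2}) this gives $\sigma_1-\sigma_0=n_0+n_1$. As $\sigma_i=\operatorname{rk}\Lambda-n_i-2q_i$, we conclude that $q_0=q_1+n_1$.

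Since $Z(D_0)$ has no one-handles, $\t|_{W'}$ extends over $Z(D_1)$. Let $\xi$ be the first Chern class of an extension. Let $f_e\in H_2(Z(D_1))$ be the class of the handle attached along $C_e$. By (\ref{eq:Qtilde}), $H_2(Z(D_i))$ is the orthogonal sum of the classes $f_e$, for the crossings $e$ of $D_i$, and a copy of $(\Lambda,Q_i)$. This copy is embedded by
$$x\longmapsto x+\sum_{e\in D_i}\eps_e\nu_e(x)f_e .$$
Let $\chi_i$ be the restriction of $\xi$ to it. Then $\chi_i$ represents $\s_i$, and
$$\chi_1=\chi_0+\sum_{e\in A}\kappa_e\nu_e,\qquad \kappa_e=\xi(f_e).$$
The $\kappa_e$ are odd, because $f_e^2=-1$ for $e\in A$. The class $\xi$ is torsion on both $\Sigma(L_i')$, so its square is additive, and
$$c_1(\t)^2=\chi_1^2-\chi_0^2-\sum_{e\in A}\kappa_e^2 .$$
The constant in Proposition \ref{prop:del} is therefore given by
$$4\Delta=c_1(\t)^2+|A|-(\sigma_1-\sigma_0)=c_1(\t)^2+b_2(W).$$
The theorem follows from that proposition and (\ref{eq:split}).
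\end{proof}

\subsection{Applications and examples}

For a knot $J$, let $\delta(J)=d(J,\s_0)$, where $\s_0$ is the only self-conjugate spin$^c$ structure on $\Sigma(J)$. This is modeled on the invariant of Manolescu and Owens \cite{MO}.

\begin{corollary}\label{cor:conc}
If the cover $W$ in Theorem \ref{thm:cob} is a rational homology cobordism, then $d(L_0,\t|_{\Sigma(L_0)})=d(L_1,\t|_{\Sigma(L_1)})$ for all $\t$. The invariant $\delta$ is a homomorphism from the smooth concordance group to $\Q$.
\end{corollary}

\begin{proof}
For the first claim, apply the theorem to $F$ and to its reverse. The double cover of a knot concordance is a spin rational homology cobordism, so $\delta$ is a concordance invariant.

Connected sum of diagrams corresponds to product of arrangements. Let $-J$ denote the concordance inverse of $J$. By Proposition \ref{prop:prod}, the function $\delta$ is subadditive and $\delta(J)+\delta(-J)\le0$. Hence
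$$\delta(J')+\delta(J)=\delta(J'\#J\#{-J})+\delta(J)\le\delta(J'\#J)+\delta(-J)+\delta(J)\le\delta(J'\#J),$$
and $\delta$ is additive.
\end{proof}

Elkies' theorem \cite{El} states that a positive definite unimodular lattice of rank $r$, all of whose characteristic covectors satisfy $\chi^2\ge r$, is isomorphic to $\Z^r$. With it we recover the following case of Donaldson's theorem \cite{Do}.

\begin{corollary}
Let $F\subset S^4$ be a smoothly embedded closed connected surface. If the double cover of $S^4$ branched along $F$ has definite intersection form, then this form is diagonalizable over $\Z$.
\end{corollary}

\begin{proof}
The cover has $b_1=0$, because $F$ is connected \cite{Ma}. After a reflection we may assume that it is negative definite. Removing two small balls centered on $F$ gives a cobordism between unknots. By Theorem \ref{thm:cob}, every characteristic covector satisfies $\chi^2+b_2\le0$.
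\end{proof}

The next statement is the obstruction used in \cite{Li}, in the stronger form studied by Greene and Owens \cite{GO}.

\begin{corollary}
Let $L$ have a connected alternating diagram, shaded so that its Goeritz lattice $\Lambda$, of rank $r$, is positive definite. Suppose that $L$ bounds a smooth surface in $B^4$ whose branched double cover is a rational homology ball; for example, $L$ may be a slice knot. Then $\Lambda$ embeds in $\Z^r$, and every coset of $\Lambda$ in $\Z^r$ meets $\{0,1\}^r$.
\end{corollary}

\begin{proof}
The spin$^c$ structures that extend over the rational homology ball form an orbit of a subgroup of $\Lambda^*/\Lambda$ of order $\sqrt{\det L}$. Let $\Lambda'\subset\Lambda^*$ be the preimage of this subgroup, and let $\chi$ represent a point of the orbit. By Corollary \ref{cor:conc} and Proposition \ref{prop:alt}, $d_\Lambda$ vanishes on the orbit.

It follows that $(\chi+2x)^2\equiv r\pmod8$ for all $x\in\Lambda'$, so that $\chi\cdot x+x^2$ is an even integer. Polarizing shows that $\Lambda'$ is integral. It is unimodular because of its index, and its characteristic covectors are the elements of $\chi+2\Lambda'$. Each of their classes modulo $2\Lambda$ has minimal norm exactly $r$. By Elkies' theorem $\Lambda'\cong\Z^r$, and each class contains a vector in $\{\pm1\}^r$.
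\end{proof}

\begin{example}
Let $J$ be the pretzel knot $P(-3,5,7)$. Up to mirror image, its arrangement lies in $\Z^2$, with coordinates $(a,b)$. It consists of five positive copies of $a$, seven positive copies of $b$, and three negative copies of $a+b$. Thus
$$Q=2(a-b)(a-2b).$$
This form is even and unimodular, of signature zero, so we may take $\chi=0$. The function $\Phi$ agrees with $Q$ on $\Z^2$, and is affine on each triangle cut out by the lines on which $a$, $b$ or $a+b$ is an integer.

The $a$-axis is a positive line. Replace its segment from $(-1,0)$ to $(1,0)$ by the edge path through $(-1,1)$ and $(0,1)$. On the resulting curve $\Phi\ge2$, so $d\ge2$ by Proposition \ref{prop:prod}(3). In the other direction, take the edge path
$$(0,0),\ (1,0),\ (1,1),\ (2,1),\ (2,2),\ (3,2)$$
together with its translates by multiples of $(3,2)$. This curve stays within bounded distance of the negative line through $(3,2)$, and $\Phi\le2$ on it. Hence $|\delta(J)|=2$.

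So $J$ is not smoothly slice, nor is any connected sum of copies of it. Its Alexander polynomial is $1$, so it is topologically slice \cite{FQ}. This knot is a classical example of the difference between the two categories, first detected by gauge theory; see \cite{Ru}.
\end{example}

\begin{example}
For $P(-2,3,7)$ the same description gives $Q=(a-2b)^2+b^2$. The minimum of $\Phi$ is $0$, so $d=0$. It is attained at the four lattice points $(0,0)$, $(1,0)$, $(2,1)$ and $(3,1)$, which span two disjoint edges. Thus $\HH_0(\s,0)$ has dimension two, and the homology records more than the correction term.
\end{example}

\begin{remark}
We end with a comment on mutation and on Heegaard Floer homology. The arrangement of a connected diagram depends only on the signed 2-isomorphism type of its Tait graph, so all of our invariants are preserved by Conway mutation. Theorem \ref{thm:tait} is a converse for reduced alternating diagrams. It shows that their Tait graphs are 2-isomorphic even if the diagrams are only known to be related through non-planar arrangements.

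For non-split alternating links, Proposition \ref{prop:alt} and \cite[\S3]{OS2} show that $d(L,\s)$ is the Heegaard Floer correction term of $\Sigma(L)$. We do not know whether the two agree for all links, or whether $d(L,\s)$ depends only on $(\Sigma(L),\s)$. The proof of Theorem \ref{thm:cob} uses the branch locus in an essential way, and it does not give Donaldson's theorem for arbitrary four-manifolds.
\end{remark}

\end{document}
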